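\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\L{{\mathbb L}}
\def\Ql{{\Q_\ell}}
\def\G{{\Gamma}}
\def\p{{\mathfrak p}}
\def\t{{\mathfrak t}}
\def\fa{{\mathfrak a}}
\def\tS{{\widetilde\Sigma}}
\def\ta{{\tilde\alpha}}
\def\tg{{\tilde\gamma}}

\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\IA}{\operatorname{IA}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\ad}{\operatorname{ad}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{bigtheorem}{Theorem}
\newtheorem{bigcorollary}[bigtheorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

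\title[On the profinite Birman exact sequence]{On the profinite Birman exact sequence of the finite-index subgroups of the mapping class group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short, elementary proof that in genus $g\ge 3$ the profinite Birman exact sequence splits over no finite-index subgroup of the mapping class group. Luo and Watanabe proved this for subgroups containing the Johnson subgroup, by means of relative completion, Hodge theory and hyperelliptic mapping class groups. Our proof uses the Johnson homomorphism and a single cubic relation in a handle-pushing subgroup. It also recovers their nonsplitting theorem for the graded Lie algebra of the Torelli group.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $S_g$ be a closed oriented surface of genus $g$, and let $\pi$ be its fundamental group. We write $\G_g$ for the mapping class group of $S_g$ and $\G_{g,1}$ for that of $S_g$ with a marked point. The Torelli groups $T_g\subset\G_g$ and $T_{g,1}\subset\G_{g,1}$ consist of the classes that act trivially on $H_1(S_g;\Z)$. A subgroup $\G$ of $\G_g$, with preimage $\G'$ in $\G_{g,1}$, has a Birman exact sequence
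\begin{equation}\label{birman}
1\to\pi\to\G'\to\G\to1
\end{equation}
and a profinite Birman exact sequence
\begin{equation}\label{profinite birman}
1\to\widehat\pi\to\widehat{\G'}\to\widehat\G\to1.
\end{equation}

For $g\ge4$, Chen \cite{chen} showed that \eqref{birman} has no section when $\G=T_g$, and Chen and Salter \cite{chen_salter} extended this to all finite-index subgroups of $T_g$ and of $\G_g$. For $g\ge4$ and $\G=\G_g$, the nonsplitting of \eqref{profinite birman} comes from the work of Hain \cite{hain_rational} (see also \cite{wat_rk}). Li, Litt, Salter and Srinivasan \cite{llss} exhibited an abelian obstruction over $\G_g$ itself for all $g\ge3$. Luo and Watanabe \cite[Thm.~1]{lw} proved that \eqref{profinite birman} has no section when $g\ge3$ and $\G$ is a finite-index subgroup containing the Johnson subgroup $K_g$, the group generated by the separating Dehn twists. They identify the relative completion of $\G$ with that of $\G_g$, pass to weight graded quotients using Hodge theory, and restrict to the hyperelliptic locus, where the obstruction of \cite{wat_hyp} applies. The hyperelliptic obstruction is also the genus three input of their later paper \cite{lw2}.

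The purpose of this paper is to prove the theorem of Luo and Watanabe without any of these tools. The hypothesis $K_g\subset\G$ turns out to be unnecessary. For a prime $\ell$, let $\Pi$ be the pro-$\ell$ completion of $\pi$.

\begin{bigtheorem}\label{main}
Let $g\ge3$, and let $\G$ be any finite-index subgroup of $\G_g$. Then neither \eqref{profinite birman} nor \eqref{birman} splits. In fact, for every prime $\ell$, the outer action $\G\to\Out(\Pi)$ does not lift to a homomorphism $\G\to\Aut(\Pi)$.
\end{bigtheorem}

To our knowledge, for general $\G$ the profinite statement is new, and so is the discrete statement in genus three. The bound on $g$ is sharp, since a Weierstrass point gives a section over a finite-index subgroup of $\G_2$.

The same argument gives the other two results of \cite{lw}. Let $\t_{g}$ and $\t_{g,1}$ be the Malcev Lie algebras of the Torelli groups, and let $L^\bullet$ denote the lower central series.

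\begin{bigtheorem}[{\cite[Thm.~2]{lw}; \cite{hain_inf} for $g\ge4$}]\label{main torelli}
For $g\ge3$, no graded Lie algebra section of $\Gr^\bullet_L\t_{g,1}\to\Gr^\bullet_L\t_g$ is $\Sp_{2g}(\Q)$-equivariant.
\end{bigtheorem}

\begin{bigcorollary}[{\cite[Cor.~3]{lw}}]\label{main cor}
For $g\ge3$, no section of $T_{g,1}\to T_g$ is $\Sp_{2g}(\Q)$-equivariant on rational first homology.
\end{bigcorollary}

Our tool is the Johnson homomorphism. Apart from textbook facts on mapping class groups and commutator calculus, we quote only Labute's presentation of the graded Lie algebra of $\pi$ and Johnson's formula for a bounding pair map.

The proof runs as follows. Put $h=g-1$. A section lifts the Johnson homomorphism from outer derivations to derivations. An averaging argument on a finite cover shows that, on the mapping classes that push a given handle around the rest of the surface, this lift is described by one scalar $\mu$. The Dehn twist about the boundary of the handle commutes with all these pushes, and this forces
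$$
(\mu-1)(\mu^2-2h\mu+1)=0.
$$
On the other hand, $S_g$ is a torus with $h$ handles attached, and pushing all of them once around the torus gives the trivial mapping class. So the scalars of these handles satisfy $\mu_1+\cdots+\mu_h=1$. The two conditions are incompatible when $h\ge2$.

Several ingredients come from earlier work. The idea of testing a section on graded Lie algebras with their symplectic symmetry is Hain's \cite{hain_inf,hain_rational}. The idea of restricting it to a handle-pushing subgroup is due to Mess \cite{mess}, and was carried out by Chen and Salter \cite{chen_salter} using Nielsen--Thurston theory and configuration spaces. A ring of $g-1$ handles is also the source of the abelian obstruction in \cite{llss}. What we add is the cubic relation (Lemma~\ref{cubic}), the averaging argument (Lemma~\ref{cover}), and the way they are combined. Since we use Dehn twists outside $T_g$, we do not recover the results of \cite{chen,chen_salter} on subgroups of the Torelli group.

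\section{The Lie algebra $\p$ and the Johnson homomorphism}
From now on $g\ge3$, $h=g-1$, and $k$ is a field of characteristic zero. Put $H=H_1(S_g;k)$, with intersection form $\langle\ ,\ \rangle$. An oriented curve and its homology class are denoted by the same letter, and $t_\gamma$ is the Dehn twist about $\gamma$. Group commutators are written $(x,y)=xyx^{-1}y^{-1}$. For a group $G$, they induce the bracket of the graded Lie ring $\Gr^\bullet_LG=\bigoplus_mL^mG/L^{m+1}G$.

\subsection{The graded Lie algebra of a surface group}
Set $\p=(\Gr^\bullet_L\pi)\otimes k$. By Labute \cite{labute},
$$
\p\cong\L(H)/(\theta),
$$
where $\L(H)$ is the free Lie algebra on $H$ and $\theta\in\Lambda^2H$ is dual to the intersection form. The degree two part of $\p$ is $\Lambda^2H/k\theta$, so $[u,v]\ne0$ whenever $u,v\in H$ are linearly independent.

Let $\Der\p=\bigoplus_{m\ge1}\Der_m\p$, where $\Der_m\p$ is the space of derivations that raise degree by $m$. By the preceding remark, $\ad:H\to\Der_1\p$ is injective. The group $\G_g$ acts on $\p$ and on $\Der\p$ through its action on $H$.

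Pro-$\ell$ completion is exact on finitely generated nilpotent groups. Hence, for the closed lower central series of $\Pi$, we have $\Gr^\bullet_L\Pi=(\Gr^\bullet_L\pi)\otimes\Z_\ell$. So for $k=\Ql$ we may also compute $\p$ from $\Pi$.

\subsection{Automorphisms and derivations}\label{johnson map}
Let $G=\pi$, or let $G=\Pi$ and $k=\Ql$. Let $\IA(G)$ be the group of automorphisms of $G$ that act trivially on $G/L^2G$. If $f\in L^m\IA(G)$ and $z\in L^nG$, then $f(z)z^{-1}\in L^{m+n}G$, and the rule $z\mapsto f(z)z^{-1}$ induces an element of $\Der_m\p$. This defines an $\Aut(G)$-equivariant homomorphism of graded Lie rings
$$
J:\Gr^\bullet_L\IA(G)\to\Der\p .
$$
It sends conjugation by $y\in G$ to $\ad\bar y$, where $\bar y\in H$ is the class of $y$. These are standard consequences of the commutator identities, valid for any filtration with $(L^m,L^n)\subset L^{m+n}$ (see \cite{andreadakis,lazard}).

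The group $T_{g,1}$ acts on $\pi$ through $\IA(\pi)$, and the degree one part of $J$ descends to the \emph{Johnson homomorphism}
$$
\tau:T_g\to\Der_1\p/\ad H.
$$

\section{The handle-pushing subgroups}
\subsection{Handles}
A \emph{handle} is a subsurface $R\subset S_g$ of genus one with one boundary curve $c$. Collapsing $R$ to a point $*$ gives a closed surface $\Sigma$ of genus $h$. There is an orthogonal decomposition
$$
H=A\oplus B,\qquad A=H_1(R;k),\qquad B=H_1(S_g\setminus R;k)=H_1(\Sigma;k).
$$
Choose symplectic bases $a,b$ of $A$ and $a_1,b_1,\dots,a_h,b_h$ of $B$, and put $\omega=[a,b]$. The defining relation of $\p$ reads $\sum_i[a_i,b_i]=-\omega$.

The \emph{handle-pushing subgroup} $P\subset T_g$ consists of the mapping classes supported in $S_g\setminus R$ that become trivial on the unmarked surface $\Sigma$. It is a central extension
\begin{equation}\label{push}
1\to\langle t_c\rangle\to P\to\pi_1(\Sigma,*)\to1
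\end{equation}
(see \cite[\S4.2]{farb_marg}). A mapping class supported in $S_g\setminus R$ normalizes $P$, and it acts on the quotient $\pi_1(\Sigma,*)$ in the natural way. A mapping class supported in $R$ centralizes $P$.

Suppose that $\alpha$ and $\beta$ are nonseparating curves that together bound a genus one subsurface $W\supset R$, and orient $\alpha$ as part of $\partial W$. Then $t_\alpha t_\beta^{-1}\in P$ pushes the handle along a simple loop parallel to $\alpha$. These elements and $t_c$ generate $P$. For $q\in P$, let $\bar q\in B$ be the homology class of its image in $\pi_1(\Sigma,*)$, with the overall sign normalized so that $\overline{t_\alpha t_\beta^{-1}}=\alpha$.

\subsection{The Johnson homomorphism on $P$}
For $x\in B$, define $\delta_x\in\Der_1\p$ by
\begin{equation}\label{delta}
\delta_xv=[x,v]\quad(v\in A),\qquad\qquad\delta_xz=\langle z,x\rangle\,\omega\quad(z\in B).
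\end{equation}
This is the derivation corresponding to $a\wedge b\wedge x\in\Lambda^3H$. Johnson's formula \cite{johnson} (see also \cite[\S6.6]{farb_marg}) says that $\tau(t_c)=0$ and $\tau(t_\alpha t_\beta^{-1})=\pm\delta_\alpha$ modulo $\ad H$. The sign is universal, and we fix the handedness of Dehn twists so that it is $+$. Since these elements generate $P$,
\begin{equation}\label{tau on P}
\tau(q)=\delta_{\bar q}\ \bmod\ad H\qquad\text{for all }q\in P.
\end{equation}

\subsection{A cubic relation}
The following is the only Lie algebra computation that we need.

\begin{lemma}\label{cubic}
Let $\mu\in k$. Put $D_x=\delta_x-\mu\ad x$ for $x\in B$, and $Z=\sum_{i=1}^h[D_{a_i},D_{b_i}]$. If $[Z,D_x]=0$ for all $x\in B$, then
$$
(\mu-1)(\mu^2-2h\mu+1)=0.
$$
\end{lemma}

\begin{proof}
Let $\fa\subset\p$ be the subalgebra generated by $A$. It contains $\omega$, and on $\fa$ we have $\delta_x=\ad x$ and $D_x=(1-\mu)\ad x$. Put
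$$
E=\ad\omega+\sum_i[\delta_{a_i},\delta_{b_i}].
$$
From $[\delta_x,\ad y]=\ad(\delta_xy)$, $\ \delta_{a_i}b_i-\delta_{b_i}a_i=-2\omega$ and $\sum_i[a_i,b_i]=-\omega$, we obtain
\begin{equation}\label{Z}
Z=\sum_i[\delta_{a_i},\delta_{b_i}]+(2h\mu-\mu^2)\ad\omega=E-(\mu^2-2h\mu+1)\ad\omega.
\end{equation}
For $x,y,z\in B$ and $v\in A$, formula \eqref{delta} gives
$$
\delta_x\delta_yz=\langle z,y\rangle[x,\omega],\qquad\delta_x\delta_yv=[\delta_xy,v]+[y,[x,v]].
$$
Since $z=\sum_i\big(\langle z,b_i\rangle a_i-\langle z,a_i\rangle b_i\big)$, it follows that
\begin{align*}
Ez&=[\omega,z]+[z,\omega]=0,\\
Ev&=[\omega,v]+\sum_i\big[-2\omega-[a_i,b_i],\,v\big]=(2-2h)[\omega,v]\in\fa.
\end{align*}
Hence $ED_xv=(1-\mu)[x,Ev]=D_xEv$. Also $[D_x,\ad\omega]=\ad(D_x\omega)=(1-\mu)\ad[x,\omega]$. So \eqref{Z} gives
$$
[Z,D_x]\,v=(1-\mu)(\mu^2-2h\mu+1)\,[[x,\omega],v].
$$
It remains to see that $[[b_1,\omega],a]\ne0$. Map $\p$ to the free Lie algebra on $X,Y$ by sending $a$ and $b_1$ to $X$, sending $b$ and $a_1$ to $Y$, and sending the other basis vectors to $0$. This is well defined, because $\theta\mapsto[X,Y]+[Y,X]=0$. The image of $[[b_1,\omega],a]$ is $-(\ad X)^3Y\ne0$.
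\end{proof}

\begin{remark}
The factor $1-2h\mu+\mu^2$ is the Lefschetz number that a self-map of $\Sigma$ would have if it acted on $H_1(\Sigma)$ by $\mu$. Thus Lemma~\ref{cubic} is an algebraic counterpart of the configuration space approach of \cite{mess,chen_salter}.
\end{remark}

\section{The homology of finite covers}
Let $p:\tS\to\Sigma$ be a connected finite unbranched cover, and let $\gamma\subset\Sigma\setminus\{*\}$ be an oriented simple closed curve. A \emph{lift} of $\gamma$ is a component $\tg$ of $p^{-1}(\gamma)$ with the induced orientation. Denote the degree of $\tg\to\gamma$ by $d(\tg)$.

If $N>0$ is divisible by every $d(\tg)$, then $t_\gamma^N$ lifts to the multitwist $\prod_\tg t_\tg^{N/d(\tg)}$, which fixes each point of $p^{-1}(*)$ (cf.\ \cite[\S2.2]{bps}). Dehn twists act on homology by transvections. So a linear map $\phi:H_1(\tS;k)\to H_1(\Sigma;k)$ intertwines this multitwist with $t_\gamma^N$ if and only if
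\begin{equation}\label{intertwine}
\langle\phi(v),\gamma\rangle\,\gamma=\sum_{\tg}\frac{\langle v,\tg\rangle}{d(\tg)}\,\phi(\tg)\qquad\text{for all }v\in H_1(\tS;k),
\end{equation}
where the sum runs over the lifts of $\gamma$.

\begin{lemma}\label{cover}
If \eqref{intertwine} holds for every nonseparating $\gamma$, then $\phi=\mu\,p_*$ for some $\mu\in k$.
\end{lemma}

\begin{proof}
Let $\ta$ be a lift of a nonseparating curve $\alpha$. If a nonseparating curve $\gamma$ is disjoint from $\alpha$, then \eqref{intertwine} with $v=\ta$ gives $\langle\phi(\ta),\gamma\rangle=0$. Such curves span $\alpha^\perp$, so
$$
\phi(\ta)=m(\ta)\,d(\ta)\,\alpha
$$
for some $m(\ta)\in k$. This applies to every nonseparating curve, and \eqref{intertwine} becomes
\begin{equation}\label{pairing}
\langle\phi(v),\gamma\rangle=\sum_\tg m(\tg)\,\langle v,\tg\rangle.
\end{equation}
Now suppose that $\alpha$ and $\gamma$ meet once transversally. Then $\ta$ meets $p^{-1}(\gamma)$ in $d(\ta)$ points, all with sign $\langle\alpha,\gamma\rangle$. Taking $v=\ta$ in \eqref{pairing} gives
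\begin{equation}\label{average}
m(\ta)=\sum_\tg\frac{|\ta\cap\tg|}{d(\ta)}\,m(\tg).
\end{equation}
That is, $m(\ta)$ is an average, with positive rational weights, of the values of $m$ on the lifts of $\gamma$ that meet $\ta$.

Choose a standard chain $\gamma_1,\dots,\gamma_{2h}$ in $\Sigma\setminus\{*\}$, so that consecutive curves meet once and the others are disjoint. These curves form a basis of $H_1(\Sigma;k)$. The complement of their union is a disk, so the preimage of their union in $\tS$ is connected.

The values of $m$ on the finitely many lifts of the $\gamma_i$ span a finite-dimensional $\Q$-vector space, which we embed $\Q$-linearly in $\R$. By \eqref{average}, if $m$ attains its maximum on one lift, then it does so on every lift that meets it. By connectedness, $m$ takes the same value $\mu$ on all the lifts. Now \eqref{pairing} gives
$$
\langle\phi(v),\gamma_i\rangle=\mu\sum_{\tg_i}\langle v,\tg_i\rangle=\mu\,\langle p_*v,\gamma_i\rangle
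$$
for all $i$ and $v$. Hence $\phi=\mu\,p_*$.
\end{proof}

\section{Proofs of the main results}
Let $\G$ be a finite-index subgroup of $\G_g$, and put $T=\G\cap T_g$. By a \emph{lift of $\tau$ over $\G$} we mean a homomorphism $D:T\to\Der_1\p$ with the following properties:
\begin{enumerate}[(a)]
\item $D(f)\bmod\ad H$ equals $\tau(f)$ for all $f\in T$;
\item $D$ is $\G$-equivariant, where $\G$ acts on $T$ by conjugation;
\item $D$ is the degree one part of a homomorphism of graded Lie rings $\Gr^\bullet_LT\to\Der\p$.
\end{enumerate}

\begin{proposition}\label{one handle}
Let $D$ be a lift of $\tau$ over $\G$, and let $R$ be a handle with handle-pushing subgroup $P$. Then there is a root $\mu\in k$ of $(X-1)(X^2-2hX+1)$ such that
$$
D(q)=\delta_{\bar q}-\mu\ad\bar q\qquad\text{for all }q\in P\cap\G.
$$
\end{proposition}

\begin{proof}
Put $Q=P\cap\G$. Its image in $\pi_1(\Sigma,*)$ has finite index $d$, so it is the fundamental group of a pointed cover $p:\tS\to\Sigma$ of degree $d$. By (a), \eqref{tau on P} and the injectivity of $\ad$, there is a unique homomorphism $\phi:Q\to H$ with
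$$
D(q)=\delta_{\bar q}-\ad\phi(q).
$$

Let $\gamma$ be a nonseparating curve in $S_g$ disjoint from $c$, and let $t=t_\gamma^N$, where $N>0$ is such that $t\in\G$. Then $t$ normalizes $Q$, and $t\delta_xt^{-1}=\delta_{tx}$ by \eqref{delta}. So (b) gives
\begin{equation}\label{equivariant}
\phi(tqt^{-1})=t\,\phi(q).
\end{equation}
In particular, $\langle\phi(q),\gamma\rangle=0$ whenever $t$ commutes with $q$. Taking $\gamma$ inside $R$ shows that $\phi(Q)\subset A^\perp=B$. Taking $\gamma$ outside $R$ then shows that $\phi$ vanishes on $Q\cap\langle t_c\rangle$. Hence $\phi$ induces a linear map $H_1(\tS;k)\to B=H_1(\Sigma;k)$.

For $\gamma$ outside $R$ and $N$ sufficiently divisible, \eqref{equivariant} says that this linear map satisfies \eqref{intertwine}. By Lemma~\ref{cover}, there is $\mu\in k$ with $\phi(q)=\mu\bar q$. Thus $D(q)=D_{\bar q}$ in the notation of Lemma~\ref{cubic}.

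Choose elements $x_j,y_j\in Q$ that map to a standard system of generators of $\pi_1(\tS)$. By \eqref{push}, the product $\prod_j(x_j,y_j)$ lies in $\langle t_c\rangle$, so it commutes with every $q\in Q$. Reading this relation in $\Gr^3_LT$ and applying (c), we obtain
$$
\Big[\sum_j[D_{\bar x_j},D_{\bar y_j}],\,D_{\bar q}\Big]=0.
$$
Since $p^*$ multiplies the cup product pairing by $d$, we have $\sum_j\bar x_j\wedge\bar y_j=d\sum_ia_i\wedge b_i$. As $D_x$ is linear in $x$, the inner sum equals $dZ$. The classes $\bar q$ with $q\in Q$ span $B$, so $[Z,D_x]=0$ for all $x\in B$. Now apply Lemma~\ref{cubic}.
\end{proof}

\begin{theorem}\label{no lift}
If $g\ge3$, there is no lift of $\tau$ over any finite-index subgroup $\G$ of $\G_g$.
\end{theorem}

\begin{proof}
Suppose that $D$ is a lift. View $S_g$ as a torus with $h$ handles $R_1,\dots,R_h$ attached, and separate the handles from one another by parallel oriented meridians $\alpha_1,\dots,\alpha_h$ of the torus. With indices taken modulo $h$, these curves cut $S_g$ into genus one subsurfaces $W_i\supset R_i$ with $\partial W_i=\alpha_i-\alpha_{i+1}$. All the $\alpha_i$ have the same nonzero homology class $x$. The element
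$$
f_i=t_{\alpha_i}t_{\alpha_{i+1}}^{-1}
$$
lies in the handle-pushing subgroup of $R_i$, and $\bar f_i=x$.

Choose $N>0$ such that every $f_i^N$ lies in $\G$. The curves $\alpha_i$ are disjoint, so $f_1^N\cdots f_h^N=1$. Applying $D$ and Proposition~\ref{one handle}, we obtain
$$
\sum_{i=1}^h\big(\delta^{(i)}_x-\mu_i\ad x\big)=0,
$$
where $\delta^{(i)}_x$ and $\mu_i$ are the derivation and the scalar attached to $R_i$. Evaluate this on a nonzero $v\in H_1(R_1;k)$. By \eqref{delta}, we have $\delta^{(1)}_xv=[x,v]\ne0$. For $i\ne1$ we have $\delta_x^{(i)}v=0$, because $v$ is orthogonal to $H_1(R_i;k)$ and to $x$. Therefore
$$
\mu_1+\cdots+\mu_h=1.
$$

Each $\mu_i$ is one of $1$ and $h\pm\sqrt{h^2-1}$. Since $h\ge2$, the integer $h^2-1$ is not a square. So the $\mu_i$ lie in the quadratic field $\Q(\sqrt{h^2-1})$, taken inside an algebraic closure of $k$, and each has trace $2$ or $2h$ over $\Q$. Taking the trace of the last equation gives $2\ge2h$, a contradiction.
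\end{proof}

\subsection{Proof of Theorem \ref{main}}
Take $k=\Ql$, and suppose that a homomorphism $\sigma:\G\to\Aut(\Pi)$ lifts the outer action. This means that, for $f\in\G$ with preimage $f'\in\G'$, the automorphism $\sigma(f)$ differs from the action of $f'$ by an inner automorphism of $\Pi$. In particular, $\sigma(T)\subset\IA(\Pi)$. Consider the homomorphism of graded Lie rings
$$
\Gr^\bullet_LT\xrightarrow{\ \sigma\ }\Gr^\bullet_L\IA(\Pi)\xrightarrow{\ J\ }\Der\p .
$$
Its degree one part satisfies (a), because $J$ takes inner automorphisms into $\ad H$. It satisfies (b), because $J$ is equivariant and $\sigma$ is defined on all of $\G$. It satisfies (c) by construction. This contradicts Theorem~\ref{no lift}, so $\sigma$ does not exist.

The group $\Aut(\Pi)$ is profinite, so the action of $\G'$ on $\Pi$ extends to $\widehat{\G'}$, and $\widehat\pi$ acts by inner automorphisms. A section $s$ of \eqref{profinite birman} would therefore give a lift
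$$
\G\to\widehat\G\xrightarrow{\ s\ }\widehat{\G'}\to\Aut(\Pi)
$$
of the outer action. A section of \eqref{birman} would give a lift $\G\to\G'\to\Aut(\Pi)$. Hence neither sequence splits. \qed

\subsection{Proof of Theorem \ref{main torelli} and Corollary \ref{main cor}}
Take $k=\Q$ and $\G=\G_g$. The Lie algebras $\Gr^\bullet_L\t_g$ and $\Gr^\bullet_L\t_{g,1}$ are $(\Gr^\bullet_LT_g)\otimes\Q$ and $(\Gr^\bullet_LT_{g,1})\otimes\Q$ (see \cite[App.~A]{quillen}), and their symplectic actions extend the conjugation actions of the mapping class groups. Let $s$ be a graded Lie algebra section whose degree one part is equivariant, and consider
$$
\Gr^\bullet_LT_g\to\Gr^\bullet_L\t_g\xrightarrow{\ s\ }\Gr^\bullet_L\t_{g,1}\xrightarrow{\ J\ }\Der\p .
$$
Its degree one part satisfies (b) and (c). It also satisfies (a), because the kernel of $H_1(T_{g,1};\Q)\to H_1(T_g;\Q)$ is the image of $H$, which $J$ maps to $\ad H$. This contradicts Theorem~\ref{no lift} and proves Theorem~\ref{main torelli}.

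A section of $T_{g,1}\to T_g$ induces a graded Lie algebra section whose degree one part is the induced map on rational first homology. So Corollary~\ref{main cor} follows as well. \qed

\end{document}
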